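\documentclass[a4paper,10pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\K}{\mathbf{K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\lea}{\le_{\K}}
\newcommand{\Ii}{\mathbb{I}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rest}{\mathord{\upharpoonright}}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{cor}[mydef]{Corollary}
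\newtheorem{question}[mydef]{Question}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{remark}[mydef]{Remark}
\newtheorem{fact}[mydef]{Fact}
\newtheorem{hypothesis}[mydef]{Hypothesis}
\newtheorem*{maina}{Theorem \ref{positive}}
\newtheorem*{mainb}{Theorem \ref{negative}}

\title[Grossberg's question is independent of ZFC]{Grossberg's question above the L\"owenheim-Skolem-Tarski number is independent of ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grossberg asked whether an abstract elementary class with one model in $\lambda$, and with some but not many models in $\lambda^+$, has a model in $\lambda^{++}$. We show that ZFC does not decide this question for cardinals above the L\"owenheim-Skolem-Tarski number.

\begin{thm}
If ZFC is consistent, then it is consistent with each of the following.
\begin{enumerate}
\item GCH holds, and for every abstract elementary class $\K$ and every regular $\lambda>\LS(\K)$, if $\Ii(\K,\lambda)=1\le \Ii(\K,\lambda^+)<2^{\lambda^+}$ then $\K$ has a model of cardinality $\lambda^{++}$.
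\item Some abstract elementary class $\K$ with $\LS(\K)=\aleph_1$ is categorical in $\aleph_2$ and $\aleph_3$ and has no model of cardinality $\aleph_4$.
\end{enumerate}
\end{thm}

No stability, locality or amalgamation is assumed in (1). The class in (2) has amalgamation and is $(<\aleph_0)$-tame, and $\aleph_1$ can be replaced there by any regular uncountable cardinal.
\end{abstract}

\maketitle

\section{Introduction}

Shelah's abstract elementary classes (AECs) \cite{sh88} are a setting for model theory in which the compactness theorem is not available. In this setting even the existence of larger models is a problem. Write $\Ii(\K,\lambda)$ for the number of isomorphism types of models of $\K$ of cardinality $\lambda$. The standard test question goes back to Grossberg \cite[Problem 5]{sh576}, and we state it in the form given in \cite[1.1]{maya}.

\begin{question}\label{gq}
Suppose that $\K$ is an AEC, $\lambda\ge\LS(\K)$, $\Ii(\K,\lambda)=1$ and $1\le\Ii(\K,\lambda^+)<2^{\lambda^+}$. Does it follow that $\K_{\lambda^{++}}\neq\emptyset$?
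\end{question}

The published partial answers add model theoretic hypotheses. Shelah treated $\lambda=\aleph_0$ for classes with a suitable countable definition \cite{sh88}. For general AECs he proved that if $2^\mu<2^{\mu^+}<2^{\mu^{++}}$, then categoricity in the \emph{three} cardinals $\mu,\mu^+,\mu^{++}$ gives a model in $\mu^{+3}$, and that the third instance of categoricity can be weakened to a bound on the number of models \cite{sh576}, \cite[\S VI]{shh}. Other results assume a frame \cite[II.4.13]{shh}, \cite{m1}, or stability together with tameness or locality \cite[12.1]{vas18}, \cite[3.14]{maya}. The strongest result of the last kind is due to Mazari-Armida, Vasey and Yang \cite{mvy}: amalgamation, no maximal model, stability and continuity of splitting, all in $\lambda$, give a model in $\lambda^{++}$. The recent work on eventual categoricity \cite{oai} concerns cardinals so large that existence is automatic.

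We show that when $\lambda>\LS(\K)$ the answer depends on set theory. In one model of GCH it is positive, with no further hypothesis on the class, at all regular cardinals at once.

\begin{maina}
Assume GCH. There is a class forcing extension, preserving cofinalities and GCH, in which the following holds for every AEC $\K$ and every regular $\lambda>\LS(\K)$. If $\Ii(\K,\lambda)=1\le\Ii(\K,\lambda^+)<2^{\lambda^+}$, then $\K$ has disjoint amalgamation in $\lambda$ and a model of cardinality $\lambda^{++}$.
\end{maina}

In that model Shelah's theorem holds without categoricity in $\mu$. The result applies in particular to every sentence of $L_{\kappa^+,\omega}$ and every regular $\lambda>\kappa$. On the other hand, one failure of GCH is enough room for a counterexample.

\begin{mainb}
Assume $V=L$. Let $\mu$ be regular and uncountable, and let $\lambda=\mu^+$. There is a cofinality preserving forcing extension in which GCH fails only at $\mu$ and there is an AEC $\K$ such that:
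\begin{enumerate}
\item $\LS(\K)=\mu$, and $\K$ has amalgamation and joint embedding and is $(<\aleph_0)$-tame;
\item $\K$ is categorical in $\lambda$ and $\lambda^+$;
\item $\K$ has no model of cardinality $\lambda^{++}$.
\end{enumerate}
\end{mainb}

So Question \ref{gq} has no positive answer in ZFC, even if one adds $2^\lambda<2^{\lambda^+}$, amalgamation and tameness. Also, stability in the theorems of \cite{maya} and \cite{mvy} on local AECs cannot be traded in ZFC for categoricity in $\lambda$ and $\lambda^+$. Theorem \ref{positive} makes no claim about singular $\lambda$ or about $\lambda=\LS(\K)$.

The proof of Theorem \ref{positive} uses no independence relation and does not count types. If there are few models in $\lambda^+$, then a generic model of cardinality $\lambda$ embeds into a model over which it is generic, and so the embedding depends continuously on the generic. From this we obtain a locality property for Galois types and a form of the small index property. Together they allow us to lift any self-embedding of the model in $\lambda$ to a given extension, which is disjoint amalgamation. Twisting a model along a square sequence, as in Lemma \ref{local}, is an idea of Shelah \cite{sh129}. The small index property for uncountable structures comes from Lascar and Shelah \cite{lash}, and was studied for AECs in \cite{ghvi}; our argument is different from theirs.

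For Theorem \ref{negative} we glue copies of a J\'onsson algebra along the Cayley tree of a free group, and then arrange that the only isomorphisms between models are the elements of that group. The second step adapts the forcing of Just, Shelah and Thomas \cite{jst} and the inverse limits of free groups of L\"ucke and Shelah \cite{lush}. Coding points by functions modulo small changes is borrowed from Shelah's example in \cite[\S 6]{sh88}.

Section 2 collects background. Section 3 proves the two theorems, in two independent parts.

\section{Preliminaries}

For the basic theory of AECs see \cite{bal}. The vocabulary of $\K$ has cardinality at most $\LS(\K)$, and $\K_\lambda$ is the class of models of cardinality $\lambda$. We do not distinguish a model from its universe.

\begin{mydef}\
\begin{enumerate}
\item $\K$ has \emph{disjoint amalgamation in $\lambda$} if for all $M_0\lea M_1,M_2$ in $\K_\lambda$ there are $\K$-embeddings $f_1,f_2$ of $M_1,M_2$ into a common model which agree on $M_0$ and satisfy $f_1[M_1]\cap f_2[M_2]=f_1[M_0]$.
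\item $\K$ is \emph{$(<\aleph_0)$-tame} if distinct Galois types over a model have distinct restrictions to some finite set.
\end{enumerate}
\end{mydef}

A $(<\aleph_0)$-tame AEC is $(<\lambda^+,\lambda)$-local in the sense of \cite{maya} for every $\lambda\geq\LS(\K)$. We use the following results of Shelah.

\begin{fact}\label{facts} Let $\lambda\ge\LS(\K)$.
\begin{enumerate}
\item \cite[3.5]{sh88} If $2^\lambda<2^{\lambda^+}$ and $\Ii(\K,\lambda)=1\le\Ii(\K,\lambda^+)<2^{\lambda^+}$, then $\K$ has amalgamation in $\lambda$.
\item \cite[\S I.2]{shh} Suppose $2^\lambda=\lambda^+$ and $\K$ is categorical in $\lambda$, with amalgamation and no maximal model in $\lambda$. Then there is $\C\in\K_{\lambda^+}$ which is \emph{homogeneous} in the following sense. Whenever $M\lea\C$ is in $\K_\lambda$, every $\lea$-extension of $M$ of cardinality at most $\lambda^+$ has a $\K$-embedding into $\C$ fixing $M$, and every $\K$-embedding of $M$ into $\C$ extends to an automorphism of $\C$.
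\item \cite[II.1.23]{shh} Let $\mathbf k$ be a nonempty ordered class of structures of cardinality $\theta$, in a vocabulary of cardinality at most $\theta$. Suppose it satisfies the AEC axioms other than the L\"owenheim-Skolem-Tarski axiom, with the chain axioms restricted to chains of length less than $\theta^+$. Then the unions of directed systems from $\mathbf k$ form an AEC with L\"owenheim-Skolem-Tarski number $\theta$, in which the strong submodels are the unions of directed subsystems. If $\theta=\LS(\K)$, then $\K_\theta$ generates $\K_{\ge\theta}$ in this way.
\end{enumerate}
\end{fact}

The next observation is well known.

\begin{prop}\label{dap}
If $\K_\lambda\ne\emptyset$ and $\K$ has disjoint amalgamation and no maximal model in $\lambda\geq\LS(\K)$, then $\K_{\lambda^{++}}\neq\emptyset$.
\end{prop}
\begin{proof}
Clearly $\K_{\lambda^+}\ne\emptyset$. Write any $M\in\K_{\lambda^+}$ as the union of an increasing continuous chain $\langle M_i:i<\lambda^+\rangle$ in $\K_\lambda$. Disjoint amalgamation gives an increasing continuous chain $\langle N_i:i<\lambda^+\rangle$ in $\K_\lambda$ with $M_i\lea N_i$, $N_i\cap M=M_i$ and $N_0\neq M_0$. Its union properly extends $M$. So no model in $\lambda^+$ is maximal.
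\end{proof}

We will force with a variant of the usual poset for adding a square sequence together with a set that it avoids. Limit ordinals are nonzero.

\begin{mydef}\label{defS}
Let $\lambda$ be regular and uncountable. The poset $\Ss=\Ss_\lambda$ consists of the sequences $s=\langle (C_\alpha,x_\alpha):\alpha\le\gamma\rangle$, where $\gamma=\gamma(s)<\lambda$ and each \emph{label} $x_\alpha$ is an ordinal below $\lambda$, such that:
\begin{enumerate}
\item $C_\alpha$ is a closed subset of $\alpha$, and is unbounded in $\alpha$ if $\alpha$ is a limit;
\item if $\beta\in C_\alpha$, then $C_\beta=C_\alpha\cap\beta$;
\item if $\beta\in C_\alpha$ is a limit, then $x_\beta=0$.
\end{enumerate}
Longer sequences are stronger. A \emph{branch} is a sequence of length $\lambda$ whose initial segments of successor length are all in $\Ss$. We write $\Qq_\lambda(J)$ for the product, with supports of size less than $\lambda$, of copies of $\Ss_\lambda$ indexed by $J$.
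\end{mydef}

\begin{mydef}
A \emph{thread} is an increasing sequence $\langle s_i:i<\sigma\rangle$ in $\Ss$, with $\sigma\le\lambda$, such that the ordinals $\gamma_i=\gamma(s_i)$ are strictly increasing and continuous, $C_{\gamma_i}=\{\gamma_j:j<i\}$, $\gamma_i$ is a successor when $i$ is not a limit, and $x_{\gamma_i}=0$ when $i$ is a limit.
\end{mydef}

\begin{remark}\label{threads}
A thread can be started above any condition, by appending $(\emptyset,0)$. If $s_i$ is the last term of a thread and $t\supseteq s_i$, we can continue by appending $(\{\gamma_j:j\le i\},0)$ to $t$. A thread of limit length $\delta<\lambda$ has exactly one continuation $s_\delta$, and changing the last label of $s_\delta$ to $1$ still gives a condition.

Hence $\Ss_\lambda$ and $\Qq_\lambda(J)$ are $\lambda$-strategically closed, and add no sequences of ordinals of length less than $\lambda$. If $\lambda^{<\lambda}=\lambda$, then $\Qq_\lambda(J)$ has the $\lambda^+$-chain condition by the $\Delta$-system lemma.
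\end{remark}

\section{Main results}

\subsection{Building a model in $\lambda^{++}$}

We isolate a property of $\K$, derive disjoint amalgamation from it, and then show that after forcing it follows from having few models. The following is assumed up to and including Theorem \ref{thmdap}.

\begin{hypothesis}\label{hyp}
$\lambda>\LS(\K)$ is regular, $\lambda^{<\lambda}=\lambda$ and $2^\lambda=\lambda^+$. The class $\K$ is categorical in $\lambda$, has amalgamation and no maximal model in $\lambda$, and has no model smaller than $\LS(\K)$. The model $\C\in\K_{\lambda^+}$ is homogeneous.
\end{hypothesis}

\emph{Small} means of cardinality less than $\lambda$. A \emph{resolution} of $N\in\K_\lambda$ is a strictly $\lea$-increasing continuous chain of $\lambda$ small models with union $N$. A \emph{base} is either the empty set or some $A\lea\C$ in $\K_\lambda$. An \emph{$A$-map} is the restriction to a small set of an automorphism of $\C$ which fixes $A$ pointwise. Restrictions, inverses and compositions of $A$-maps are $A$-maps.

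\begin{mydef}
A \emph{system} over a base $A$ is a family $\langle W_s,a_s:s\in\Ss\rangle$ such that:
\begin{enumerate}
\item $W_s\in\K$ is small, and $a_s$ is a $\K$-embedding of a small $\lea$-submodel of $A$ into $W_s$ (the empty map if $A=\emptyset$);
\item if $s\subseteq t$, then $W_s\lea W_t$ and $a_s\subseteq a_t$;
\item for every branch $b$, the model $W_b=\bigcup_{s\subseteq b}W_s$ has cardinality $\lambda$ and the map $a_b=\bigcup_{s\subseteq b}a_s$ has domain $A$.
\end{enumerate}
\end{mydef}

\begin{mydef}\label{cont}
$\K$ has \emph{continuous embeddings in $\lambda$} if for every system over a base there are $s_*\in\Ss$ and partial functions $\langle F_t:t\supseteq s_*\rangle$, increasing with $t$, such that every $s\supseteq s_*$ has an extension $t$ with the following property: $F_t\rest W_s$ is a $\K$-embedding of $W_s$ into $\C$, and $F_t\circ a_s\subseteq\id$. We then say that $t$ \emph{settles} $s$.
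\end{mydef}

Given such data, call a thread \emph{active} if it starts above $s_*$ and each $s_{i+1}$ settles $s_i$. By Remark \ref{threads}, every extension of $s_*$ lies below an active thread of length $\lambda$. If $b$ is the union of such a thread, then
\[F_b=\bigcup_{i<\lambda}F_{s_{i+1}}\rest W_{s_i}\]
is a $\K$-embedding of $W_b$ into $\C$, and $F_b\circ a_b=\id_A$.

The first consequence of continuous embeddings is a locality property.

\begin{lem}\label{local}
Assume $\K$ has continuous embeddings in $\lambda$. Let $A$ be a base and let $B\subseteq\C$ have cardinality at most $\lambda$. There is $N\lea\C$ in $\K_\lambda$ containing $A\cup B$, with a resolution $\langle Z_i:i<\lambda\rangle$, such that:
\begin{enumerate}
\item[(a)] every $A$-map with domain and range in $N$ extends, on any larger small subset of $N$, to an $A$-map with range in $N$;
\item[(b)] if $\delta<\lambda$ is a limit, $u:Z_\delta\to\C$, and $u\rest Z_i$ is an $A$-map for all $i<\delta$, then $u$ is an $A$-map.
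\end{enumerate}
\end{lem}
\begin{proof}
For $\chi$ large, take $\mathfrak N\prec H(\chi)$ of cardinality $\lambda$ which is closed under small sequences, includes $\lambda\cup A\cup B$, and has $\C$, $A$ and the set of small $\lea$-submodels of $\C$ as elements. Let $N=\mathfrak N\cap\C$. This is a directed union of small $\lea$-submodels of $\C$, so $N\lea\C$. Clause (a) holds by elementarity.

Fix a resolution $\langle Z_i:i<\lambda\rangle$ of $N$. If $A\neq\emptyset$, thin it out so that $A\cap Z_i\lea A$ for all $i$. Call a limit $\delta$ \emph{bad} if (b) fails at $\delta$. By elementarity each bad $\delta$ has a counterexample $u_\delta$ with range in $N$. It is a $\K$-embedding, being the union of a chain of $\K$-embeddings. It suffices to find a club with no bad points, since we may then restrict the resolution to that club.

By induction on $\gamma=\gamma(s)$ we define a small model $W_s$ and a $\K$-embedding $\phi_s:W_s\to N$. With $s$ understood, write $W_\beta$ and $\phi_\beta$ for the objects attached to $s\rest(\beta+1)$. We require:
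\begin{enumerate}
\item $\langle W_\beta:\beta\le\gamma\rangle$ is strictly $\lea$-increasing and continuous;
\item $\phi_\gamma\phi_\beta^{-1}$ is an $A$-map for all $\beta\le\gamma$;
\item if $\gamma$ is not a limit, then $\ran\phi_\gamma=Z_j$ for some $j\ge\gamma$;
\item if $\gamma$ is a successor or $x_\gamma=0$, then $\phi_\beta\subseteq\phi_\gamma$ for all $\beta\in C_\gamma$.
\end{enumerate}

\fbox{Construction} Let $W_0=Z_0$ and $\phi_0=\id$. For $\gamma>0$, the maps $\phi_\beta$ with $\beta\in C_\gamma$ form a chain, by (4) and clauses (2) and (3) of Definition \ref{defS}.

Suppose $\gamma=\beta+1$. If $C_\gamma=\emptyset$, let $v$ be the identity on $\ran\phi_\beta$. Otherwise let $\beta'=\max C_\gamma$, and use (a) to extend the $A$-map $(\phi_\beta\phi_{\beta'}^{-1})^{-1}$ to an $A$-map $v:\ran\phi_\beta\to N$. Then $v\phi_\beta\supseteq\phi_{\beta'}$. In both cases choose $j\ge\gamma$ with $\ran(v\phi_\beta)\subsetneq Z_j$, and extend $v\phi_\beta$ to an isomorphism $\phi_\gamma$ from an extension $W_\gamma$ of $W_\beta$ onto $Z_j$.

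Suppose $\gamma$ is a limit. Let $W_\gamma=\bigcup_{\beta<\gamma}W_\beta$ and $\psi=\bigcup_{\beta\in C_\gamma}\phi_\beta$. Put $\phi_\gamma=u_\gamma\psi$ if all of the following hold: $x_\gamma\ne0$, $\gamma$ is bad, $\ran\psi=Z_\gamma$, and for each $\beta\in C_\gamma$ there is $i<\gamma$ with $\ran\phi_\beta\subseteq Z_i$. Otherwise put $\phi_\gamma=\psi$. For $\beta\in C_\gamma$ the map $\phi_\gamma\phi_\beta^{-1}$ is an identity map or a restriction of some $u_\gamma\rest Z_i$ with $i<\gamma$. So it is an $A$-map, and (2) follows for all $\beta$ by composition.

\fbox{Enough} Let $a_s=\phi_s^{-1}\rest(A\cap\ran\phi_s)$. By (2) these maps increase with $s$ and are continuous at limits. With (1) and (3), this shows that $\langle W_s,a_s\rangle$ is a system over $A$. Apply Definition \ref{cont} to it.

Let $\langle s_i:i<\lambda\rangle$ be an active thread with union $b$. By (3) and (4), $\phi=\bigcup_i\phi_{s_i}$ is an isomorphism from $W_b$ onto $N$. So $F_b\phi^{-1}$ is a $\K$-embedding of $N$ into $\C$ which fixes $A$, and it extends to an automorphism $k$ of $\C$.

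There is a club of limits $\delta$ such that $\gamma(s_\delta)=\delta$ and, for each $i<\delta$, $\ran\phi_{s_i}\subseteq Z_j$ for some $j<\delta$. For such $\delta$ the map $\psi=\phi_{s_\delta}$ is onto $Z_\delta$. Suppose that one such $\delta$ is bad. Let $s'$ be $s_\delta$ with its last label changed to $1$. Then $W_{s'}=W_{s_\delta}$ and $\phi_{s'}=u_\delta\psi$. Take an active thread of length $\lambda$ above $s'$, and define $b'$, $\phi'$, $k'$ from it in the same way.

Both $b$ and $b'$ extend every $s_i$ with $i<\delta$. Hence $F_b$ and $F_{b'}$ agree on $W_{s'}=\bigcup_{i<\delta}W_{s_i}$. It follows that $\phi'\psi^{-1}=(k'^{-1}k)\rest Z_\delta$ is an $A$-map. By (2), $\phi'(u_\delta\psi)^{-1}$ is also an $A$-map. Therefore so is
\[u_\delta=\bigl(\phi'(u_\delta\psi)^{-1}\bigr)^{-1}\circ\phi'\psi^{-1},\]
contrary to the choice of $u_\delta$.
\end{proof}

Assume that $\K$ has continuous embeddings in $\lambda$, and fix a model $M$ with a resolution $\langle X_i:i<\lambda\rangle$ given by Lemma \ref{local} for the empty base. Let $H$ be the group of automorphisms of $\C$ which map $M$ onto $M$. Every automorphism of $M$ extends to a member of $H$.

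\begin{cor}\label{hom}
Every $\emptyset$-map with domain and range in $M$ extends to a member of $H$.
\end{cor}
\begin{proof}
Apply clause (a) to the map and to its inverse, to extend it to an $\emptyset$-map into $M$ whose domain is some $X_j$ and whose range contains a prescribed $X_i$. Repeat this $\lambda$ times with $i$ and $j$ increasing, using clause (b) at limits. The union is an automorphism of $M$.
\end{proof}

The second consequence is a form of the small index property.

\begin{mydef}
A \emph{support} of $Z\subseteq\C$ is a small $X\subseteq M$ such that every automorphism of $M$ fixing $X$ pointwise extends to an automorphism of $\C$ fixing $Z$ pointwise.
\end{mydef}

\begin{lem}\label{support}
Assume $\K$ has continuous embeddings in $\lambda$. Then every small $Z\subseteq\C$ has a support.
\end{lem}
\begin{proof}
Take $N\lea\C$ in $\K_\lambda$ containing $M\cup Z$, and a resolution $\langle N_i:i<\lambda\rangle$ with $Z\subseteq N_0$. List the $\emptyset$-maps with domain and range in $M$ as $\langle v_x:x<\lambda\rangle$. We define a system over $M$ in which each $a_s$ is one of these maps and has some $X_j$ as its domain.

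\fbox{Construction} We use induction on $\gamma=\gamma(s)$, with the same abbreviations as before. Let $a_0=\id_{X_0}$. If $\gamma=\beta+1$, call $v_x$ \emph{suitable} if it extends $a_\beta$, its domain is $X_j$ for some $j\ge\gamma$, and its range contains $X_\gamma$. Let $a_\gamma=v_{x_\gamma}$ if this map is suitable, and let $a_\gamma$ be any suitable map otherwise. At limits take the union, which is an $\emptyset$-map by Lemma \ref{local}(b). Let $W_s=N_j$ for the least $j\ge\gamma$ such that $\ran a_s\subseteq N_j$.

For every branch $b$ we have $W_b=N$ and $a_b\in\Aut(M)$. By Corollary \ref{hom} we also have:
\begin{itemize}
\item[$(*)$] if $v_x\supseteq a_s$, then $s$ has an extension $s'$ with $a_{s'}\supseteq v_x$.
\end{itemize}

\fbox{Enough} Apply Definition \ref{cont} and let $t$ settle $s_*$. Then $F_t$ is defined on $Z$. We show that $X=\ran a_t$ is a support of $Z$. Let $h\in\Aut(M)$ fix $X$ pointwise, so that $ha_t=a_t$.

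We build active threads $\langle s_i:i<\lambda\rangle$ and $\langle s'_i:i<\lambda\rangle$ above $t$ with $ha_{s_i}\subseteq a_{s'_i}$. Choose $s_0$ freely and then $s'_0$ by $(*)$. Given $s_i$ and $s'_i$, use $(*)$ to extend $s_i$ so that its map contains $h^{-1}a_{s'_i}$, extend further to settle $s_i$, and continue the first thread to $s_{i+1}$. Now $ha_{s_{i+1}}\supseteq a_{s'_i}$. So we can extend $s'_i$ so that its map contains $ha_{s_{i+1}}$, settle $s'_i$, and continue the second thread to $s'_{i+1}$. At limits both threads continue and the inclusion is preserved.

The resulting branches satisfy $a_{b'}=ha_b$. Extend $F_b$ and $F_{b'}$ to automorphisms $k$ and $k'$ of $\C$. Both agree with $F_t$ on $Z$, while $k\rest M=a_b^{-1}$ and $k'\rest M=a_{b'}^{-1}$. So $k'^{-1}k$ fixes $Z$ pointwise and extends $h$.
\end{proof}

\begin{thm}\label{thmdap}
If $\K$ has continuous embeddings in $\lambda$, then $\K$ has disjoint amalgamation in $\lambda$.
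\end{thm}
\begin{proof}
Let $M_0\lea M_1,M_2$ be in $\K_\lambda$. By categoricity and homogeneity we may assume that $M_0=M$ and $M_2\lea\C$. Choose an isomorphism $f:M_1\to M$ and let $e=f\rest M$. It suffices to extend $e$ to a $\K$-embedding $\tilde e:M_2\to\C$ which sends $M_2\setminus M$ outside $M$, since then $f$ and $\tilde e$ form a disjoint amalgam.

By homogeneity the small restrictions of $e$ are $\emptyset$-maps, so by Corollary \ref{hom} they extend to members of $H$. Call a map $u$ with small domain a \emph{lift} if for every small $X\subseteq M$ some member of $H$ extends both $u$ and $e\rest X$.

\underline{Claim}: Let $X$ be a support of a small set $Z$.
\begin{enumerate}
\item If $k,k'\in H$ agree on $X$, then $(k'^{-1}k)\rest Z$ is an $M$-map.
\item If $k\in H$ agrees with $e$ on $X$, then $k\rest Z$ is a lift.
\end{enumerate}

\underline{Proof of Claim}: In (1), $(k^{-1}k')\rest M$ fixes $X$, so it extends to some $l\in H$ fixing $Z$. Then $kl$ agrees with $k$ on $Z$ and with $k'$ on $M$. So $k'^{-1}kl$ fixes $M$ and extends $(k'^{-1}k)\rest Z$. For (2), given a small $X'\subseteq M$ containing $X$, take $k'\in H$ extending $e\rest X'$. The map $kl$ just described extends $k\rest Z$ and $e\rest X'$. This proves the Claim.

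Let $N\supseteq M_2$ and $\langle Z_i:i<\lambda\rangle$ be given by Lemma \ref{local} for the base $M$. We build an increasing continuous chain of lifts $u_i$ with $\dom u_i=Z_i$.

\fbox{Construction} The lift $u_0$ exists by (2). Given $u_i$, take a support $X$ of $Z_{i+1}$ and $k\in H$ extending $u_i$ and $e\rest X$, and let $u_{i+1}=k\rest Z_{i+1}$.

Let $\delta$ be a limit and $u_\delta=\bigcup_{i<\delta}u_i$. Take a support $X$ of $Z_\delta$ and $k\in H$ extending $e\rest X$. Each $u_i$ with $i<\delta$ extends to some $k_i\in H$ which agrees with $e$, and so with $k$, on $X$. By (1), $k^{-1}u_i$ is an $M$-map. By Lemma \ref{local}(b), $k^{-1}u_\delta$ extends to an automorphism $l$ of $\C$ fixing $M$ pointwise. Now $kl\in H$ extends $u_\delta$ and $e\rest X$, so $u_\delta$ is a lift by (2).

\fbox{Enough} The union of the $u_i$ is a $\K$-embedding of $N$ into $\C$. Every lift agrees with $e$ on the points of $M$ in its domain, and sends the other points outside $M$. So the restriction of this union to $M_2$ is the required $\tilde e$.
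\end{proof}

We now obtain continuous embeddings by forcing. For a generic $G\subseteq\Qq_\lambda(\lambda^+)$ and a set $J\subseteq\lambda^+$ in the ground model, $G\rest J$ is the induced generic for $\Qq_\lambda(J)$.

\begin{lem}\label{force}
Let $V$ satisfy GCH, let $\lambda$ be regular and uncountable, and let $G$ be $\Qq_\lambda(\lambda^+)$-generic over $V$. Let $V^*$ be a forcing extension of $V[G]$ which adds no $\lambda$-sequences of ordinals, satisfies GCH, and has the same cardinals as $V$. In $V^*$, suppose that $\K$, $\lambda$ and $\C$ satisfy Hypothesis \ref{hyp} and that $\Ii(\K,\lambda^+)<2^{\lambda^+}$. Then $\K$ has continuous embeddings in $\lambda$.
\end{lem}
\begin{proof}
In $V^*$ fix a system $\langle W_s,a_s\rangle$ over a base $A$, and a resolution of $A$ if $A\neq\emptyset$. We may assume that the vocabulary and the universes of all these models consist of ordinals. Let $\theta=\LS(\K)$, and let $\mathbf k$ be the restriction of $(\K_\theta,\lea)$ to the models whose universe is a subset of $\lambda$. As $\lambda^\theta=\lambda$, all of these data are coded by a $\lambda$-sequence of ordinals. So they lie in $V[G]$, and by the chain condition they lie in $V[G\rest\alpha]$ for some $\alpha<\lambda^+$.

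Consider a model $U=V[G\rest J]$ with $\alpha\subseteq J\subseteq\lambda^+$. It has the same small sequences of ordinals as $V^*$. So in $U$ the closure of $\mathbf k$ under isomorphism satisfies the hypothesis of Fact \ref{facts}(3), and generates an AEC $\K^U$. Membership and the order relation are witnessed by directed systems, which gives the following.
\begin{enumerate}
\item[(i)] Models and strong embeddings of $\K^U$ are models and strong embeddings of $\K$.
\item[(ii)] $\K^U$ and $\K$ agree on small models. If $U=V[G]$, they also agree on models of cardinality $\lambda$.
\item[(iii)] If $N\in\K^U$ and $X\subseteq N$ is small, then $X\lea N$ has the same meaning in $U$ and in $V^*$. Indeed, by coherence it can be tested inside any small strong submodel of $N$ that contains $X$.
\end{enumerate}

By (ii), $V[G]$ satisfies the statement that the class generated by $\mathbf k$ is categorical in $\lambda$ and has amalgamation and no maximal model in $\lambda$. Increase $\alpha$ to contain the support of a condition in $G$ forcing this. The statement is then forced over $V[G\rest\alpha]$ by every condition of $\Qq_\lambda(\lambda^+\setminus\alpha)$.

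Let $J\in V$ be a subset of $\lambda^+\setminus\alpha$ of cardinality $\lambda^+$. Since $\Qq_\lambda(J)\cong\Qq_\lambda(\lambda^+\setminus\alpha)$, the statement holds in $U_J=V[G\rest(\alpha\cup J)]$. Also $2^\lambda=\lambda^+$ in $U_J$. By Fact \ref{facts}(2), $U_J$ contains a model $\D_J$ which is homogeneous in the sense of $U_J$, and by categoricity we can arrange that $A\lea\D_J$ if $A\ne\emptyset$.

There are $\lambda^{++}$ such sets $J$. In $V^*$ there are at most $\lambda^+$ models of cardinality $\lambda^+$ up to isomorphism, and $A$ has at most $\lambda^+$ embeddings into each. So there are $J\ne J'$ such that $\D_J$ and $\D_{J'}$ are isomorphic over $A$ in $V^*$. By symmetry we may fix $\xi\in J'\setminus J$. Let $b$ be the branch added by coordinate $\xi$.

In $U_{J'}$ the structure $W_b$ is a model of cardinality $\lambda$, and $a_b$ is a strong embedding if $A\neq\emptyset$, by (ii), (iii) and the chain axioms. So $U_{J'}$ has a strong embedding of $W_b$ into $\D_{J'}$ which extends $a_b^{-1}$. Composing with the isomorphism, we get in $V^*$ a $\K$-embedding $F:W_b\to\D_J$ with $Fa_b=\id_A$.

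The map $F$ has cardinality $\lambda$, so it belongs to $V[G]=U[b]$, where $U=V[G\rest(\lambda^+\setminus\{\xi\})]$. Note that $\D_J\in U$. For $s\in\Ss$ let $E_s$ be the set of $\K$-embeddings $f:W_s\to\D_J$ with $fa_s\subseteq\id$. By (iii), $\langle E_s:s\in\Ss\rangle\in U$. Choose an $\Ss$-name $\dot F\in U$ for $F$, and $s_*\subseteq b$ forcing over $U$ that $\dot F$ is a function and $\dot F\rest W_s\in E_s$ for all $s$ in the generic filter.

In $V^*$ fix a $\K$-embedding $\iota:\D_J\to\C$ which fixes $A$. For $t\supseteq s_*$ let
\[F_t=\{(w,\iota(d)): t\Vdash \dot F(w)=d\},\]
where forcing is over $U$. These functions increase with $t$. Since $\Ss$ adds no small sequences to $U$, every $s\supseteq s_*$ has an extension $t$ deciding $\dot F\rest W_s$. Such a $t$ settles $s$.
\end{proof}

\begin{thm}\label{positive}
Assume GCH. There is a class forcing extension, preserving cofinalities and GCH, in which the following holds for every AEC $\K$ and every regular $\lambda>\LS(\K)$. If $\Ii(\K,\lambda)=1\le\Ii(\K,\lambda^+)<2^{\lambda^+}$, then $\K$ has disjoint amalgamation in $\lambda$ and a model of cardinality $\lambda^{++}$.
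\end{thm}
\begin{proof}
Use the Easton support iteration which forces with $\Qq_\lambda(\lambda^+)$ at each regular uncountable $\lambda$. That iterand has cardinality $\lambda^+$, is $\lambda$-strategically closed and has the $\lambda^+$-chain condition. The standard analysis of such iterations applies (see \cite[\S 7]{cum}). The part up to and including stage $\lambda$ has the $\lambda^+$-chain condition and a dense subset of size $\lambda^+$, and the remainder is forced to be $\lambda^+$-strategically closed. Hence cofinalities and GCH are preserved, both by the initial segments and by the whole iteration, and the stages above $\lambda$ add no $\lambda$-sequences of ordinals.

Let $\K$ and $\lambda$ be as in the statement, in the final model, and discard the models smaller than $\LS(\K)$. The class has amalgamation in $\lambda$ by Fact \ref{facts}(1). It has no maximal model in $\lambda$, because it is categorical in $\lambda$ and $\K_{\lambda^+}\neq\emptyset$. So Hypothesis \ref{hyp} holds. Apply Lemma \ref{force}, with the model obtained before stage $\lambda$ in the role of $V$. The conclusion follows from Theorem \ref{thmdap} and Proposition \ref{dap}.
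\end{proof}

\begin{remark}
For a single $\lambda$, the set forcing $\Qq_\lambda(\lambda^+)$ suffices: take $V^*=V[G]$ in Lemma \ref{force}.
\end{remark}

\subsection{A class with no model in $\lambda^{++}$}

We start in $L$, with $\mu$ regular and uncountable and $\lambda=\mu^+$. Besides GCH we use only the existence of a $\lambda$-Kurepa tree \cite{dev}. That is, there are distinct functions $r_x:\lambda\to2$ for $x<\lambda^+$ such that for each $\epsilon<\lambda$ there are at most $\mu$ distinct restrictions $r_x\rest\epsilon$. For $x\ne y$ let $\Delta(x,y)$ be the first place where $r_x$ and $r_y$ differ.

Let $\Omega=\lambda^+$, and for $\alpha<\lambda^+$ let $\Omega_\alpha$ be the ordinal $\lambda\cdot(1+\alpha)$. Fix bijections $e_\alpha:\Omega_\alpha\to\lambda$, and a bijection $\pr:\Omega^2\to\Omega$ which maps each $\Omega_\alpha^2$ onto $\Omega_\alpha$.

\begin{mydef}
A set $S\subseteq\Omega$ is \emph{closed} if:
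\begin{enumerate}
\item[(C1)] $\pr(x,y)\in S$ if and only if $x,y\in S$;
\item[(C2)] $\Delta(x,y)\in S$ for all distinct $x,y\in S$;
\item[(C3)] $S\cap\lambda$ is an ordinal;
\item[(C4)] if $y\in S$ and $\alpha$ is least with $y\in\Omega_\alpha$, then $e_\alpha[S\cap\Omega_\alpha]=S\cap\lambda$.
\end{enumerate}
\end{mydef}

These conditions define a finitary closure operator $\Cl$, and $|\Cl(S)|\le|S|+\mu$. By (C1), the closure of a nonempty finite set is the closure of a single point. By (C4), the closed sets containing $\lambda$ are exactly $\Omega$ and the sets $\Omega_\alpha$.

Let $\Gamma$ be the free group on generators $g_i$, $i<\lambda^+$. A \emph{letter} is a generator or its inverse. Choose permutations $f_{g_i}$ of $\Omega$ with $f_{g_i}[\Omega_\alpha]=\Omega_{i+\alpha}$ for all $\alpha$, and let $f_{g_i^{-1}}=f_{g_i}^{-1}$. For a letter $\ell$, let $D_\ell(x)$ be the least set $S$ containing $x$ such that both $S$ and $f_\ell[S]$ are closed. It has cardinality at most $\mu$.

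\begin{mydef}
A pair $(x,x')\in\Omega^2$ is an \emph{$\ell$-step} if $D_\ell(x)=D_\ell(f_\ell^{-1}(x'))$.
\end{mydef}

The pair $(x,f_\ell(x))$ is an $\ell$-step, and each $x$ begins at most $\mu$ many $\ell$-steps. Since $D_{\ell^{-1}}(f_\ell(x))=f_\ell[D_\ell(x)]$, the pair $(x,x')$ is an $\ell$-step if and only if $(x',x)$ is an $\ell^{-1}$-step.

Let $Q=\Omega\times\mu$, and write $\bar z$ for the first coordinate of $z\in Q$, and likewise for subsets of $Q$. Let $\Sigma$ be the group of permutations of $\mu$ which move fewer than $\mu$ points, so $|\Sigma|=\mu$. For functions on $\mu$, $c=^*c'$ means that $c$ and $c'$ agree outside a bounded set.

\begin{lem}\label{generic}
There is a $(<\mu)$-closed forcing of cardinality $\lambda^+$ with the $\mu^+$-chain condition which adds an action of $\Gamma$ on $Q$, functions $t_i:\mu\to\Sigma$ for $i<\lambda^+$, and functions $c_z:\mu\to\mu$ for $z\in Q$, with the following properties.
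\begin{enumerate}
\item[(G1)] $(\bar z,\overline{\ell z})$ is an $\ell$-step for every letter $\ell$ and every $z\in Q$.
\item[(G2)] Suppose that for all $n<\omega$, $(x_n,x_{n+1})$ is an $\ell_n$-step and $\ell_{n+1}\ne\ell_n^{-1}$. Then there are $z_n\in Q$ with $\bar z_n=x_n$ and $z_{n+1}=\ell_nz_n$ for all $n$.
\item[(G3)] If $z\ne z'$, then $c_z(\nu)\ne c_{z'}(\nu)$ for all large $\nu<\mu$. For every $i$ and $z$, $c_{g_iz}(\nu)=t_i(\nu)(c_z(\nu))$ for all large $\nu<\mu$.
\item[(G4)] If $t:\mu\to\Sigma$ and every proper initial segment of $t$ is an initial segment of some $t_i$, then $t$ is one of the $t_i$.
\end{enumerate}
\end{lem}
\begin{proof}
A condition $p$ consists of:
\begin{itemize}
\item an ordinal $\delta<\mu$, and sets $I\subseteq\lambda^+$ and $U\subseteq Q$ of size less than $\mu$;
\item for $i\in I$, a partial injection $g_i^p$ from $U$ to $U$ such that $(\bar z,\overline{g_i^p(z)})$ is a $g_i$-step whenever it is defined;
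\item functions $t_i^p:\delta\to\Sigma$ for $i\in I$, and $c_z^p:\delta\to\mu$ for $z\in U$;
\item a set $E$ of fewer than $\mu$ nonempty sequences from $\Sigma$, each of length at most $\delta$, none of which is an initial segment of any $t_i^p$.
\end{itemize}
We let $q\le p$ if each component of $q$ extends that of $p$, and for every $\nu\in[\delta^p,\delta^q)$:
\begin{itemize}
\item $z\mapsto c_z^q(\nu)$ is injective on $U^p$;
\item $c^q_{z'}(\nu)=t_i^q(\nu)(c_z^q(\nu))$ whenever $i\in I^p$ and $g_i^p(z)=z'$.
\end{itemize}
The union of a descending sequence of length less than $\mu$ is a lower bound for it.

Any $z$ can be added to $U$, with $c_z$ arbitrary. Any $i$ can be added to $I$, by giving $t_i$ a first term (if $\delta>0$) different from the first terms of all members of $E$. Any $z$ can be put into the domain or range of $g_i$, because $\{f_{g_i}^{\pm1}(\bar z)\}\times\mu$ contains points outside $U$. Finally, $\delta$ can be increased arbitrarily below $\mu$. At each new $\nu$ choose $z\mapsto c_z(\nu)$ injective, and extend the partial injection $c_z(\nu)\mapsto c_{g_i^p(z)}(\nu)$ to a member $t_i(\nu)$ of $\Sigma$. So the generic filter yields permutations $g_i$ of $Q$ and functions $t_i$, $c_z$ satisfying (G1) and (G3).

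For the chain condition, take $\mu^+$ conditions. As $\mu^{<\mu}=\mu$, we may assume that the sets $I$ and $U$ form $\Delta$-systems with roots $I_*$ and $U_*$, and that the conditions agree on $\delta$, on $E$, and on $t_i$ and $c_z$ for $i\in I_*$ and $z\in U_*$. For such $i$ and $z$ there are at most $\mu$ possible values of $g_i^p(z)$ and of $(g_i^p)^{-1}(z)$, counting ``undefined'', so we may assume that the conditions agree on these too. The union of any two of them is then a common extension.

For (G2), note that the given sequences lie in the ground model. Given $p$, we may assume that the relevant indices are in $I^p$. Choose distinct $z_n\in(\{x_n\}\times\mu)\setminus U^p$ and add them to $U$. Add $(z_n,z_{n+1})$ to $g_i^p$ if $\ell_n=g_i$, and add $(z_{n+1},z_n)$ if $\ell_n=g_i^{-1}$. Since $\ell_{n+1}\ne\ell_n^{-1}$, the maps remain partial injections. So (G2) holds by density.

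For (G4), suppose $p_0$ forces that $\dot t:\mu\to\Sigma$ differs from every $t_i$. Choose $p_{n+1}\le p_n$ with $\delta^{p_{n+1}}>\delta^{p_n}$, deciding $\dot t\rest\delta^{p_n}$, and forcing that $\dot t$ differs below $\delta^{p_{n+1}}$ from each $t_i$ with $i\in I^{p_n}$. The union $q$ of the $p_n$ decides $\dot t\rest\delta^q$ to be a sequence $\sigma$ different from every $t_i^q$. Adding $\sigma$ to $E^q$ gives a condition forcing that no $t_i$ extends $\dot t\rest\delta^q$.
\end{proof}

From now on we work in this extension. Cofinalities are preserved, $\mu^{<\mu}=\mu$, and counting names shows that $2^\mu=2^\lambda=\lambda^+$ and that GCH holds at every cardinal other than $\mu$. By (G1),
\begin{equation}\label{move}
\ell[S\times\mu]=f_\ell[S]\times\mu\quad\text{whenever $S$ and $f_\ell[S]$ are closed.}
\end{equation}
In particular, $g_i[\Omega_\alpha\times\mu]=\Omega_{i+\alpha}\times\mu$.

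View $\Gamma$ as the vertex set of a tree, with $v$ adjacent to $\ell v$ for each letter $\ell$. A \emph{point} is a vertex or an end of this tree, and $[\xi,\eta]$ is the set of vertices on the path between the points $\xi$ and $\eta$. An \emph{approach} to $\eta$ is the constant sequence with value $\eta$ if $\eta$ is a vertex, and a ray converging to $\eta$ if $\eta$ is an end. Each vertex $v$ gives a finitary closure operator on $Q$:
\[\cl_v(s)=v^{-1}\bigl[\Cl(\overline{v[s]})\times\mu\bigr].\]

\begin{mydef}
A set $Y\subseteq Q$ is \emph{located at} a point $\eta$ if, for an approach $\langle v_n:n<\omega\rangle$ to $\eta$, every finite $s\subseteq Y$ satisfies $\cl_{v_n}(s)\subseteq Y$ for all large $n$. Let $\F$ be the family of sets located at some point.
\end{mydef}

The choice of approach does not matter. The family $\F$ is invariant under $\Gamma$, because $\cl_{vg^{-1}}(g[s])=g[\cl_v(s)]$ and $v\mapsto vg^{-1}$ is an automorphism of the tree. The next lemma is the only use of (G2).

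\begin{lem}\label{interp}
Let $X\subseteq Y$ be located at $\xi$ and $\eta$ respectively. Then $\cl_v(X)\subseteq Y$ for every $v\in[\xi,\eta]$.
\end{lem}
\begin{proof}
We first show the following.
\begin{itemize}
\item[$(\dagger)$] If $s\subseteq Q$ is finite, $\bar s\subseteq\Cl(x)$ and $\ell$ is a letter, then there is an $\ell$-step $(x,x')$ with $\overline{\ell[s]}\subseteq\Cl(x')$.
\end{itemize}
Let $D=D_\ell(x)$. By \eqref{move}, the finite set $\overline{\ell[s]}\cup\{f_\ell(x)\}$ lies in the closed set $f_\ell[D]$. Choose $x'$ with the same closure as this finite set, and let $D'=D_\ell(f_\ell^{-1}(x'))$. Since $x'\in f_\ell[D]$, we have $D'\subseteq D$. Since $f_\ell[D']$ is closed and contains $x'$, it contains $f_\ell(x)$, so $D\subseteq D'$. This proves $(\dagger)$.

Now let $s\subseteq X$ be finite and nonempty, and let $y\in\cl_v(s)$. Choose $v_0\in[\xi,v]$ with $\cl_{v_0}(s)\subseteq X$. Let $\langle v_n:n<\omega\rangle$ be a ray which follows the path from $v_0$ through $v=v_k$ to $\eta$, and is continued arbitrarily if $\eta$ is a vertex. Write $v_{n+1}=\ell_nv_n$.

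Choose $x_0$ with $\Cl(x_0)=\Cl(\overline{v_0[s]})$. By $(\dagger)$ choose $\ell_n$-steps $(x_n,x_{n+1})$ for $n<k$ so that $\overline{v_n[s]}\subseteq\Cl(x_n)$ for all $n\le k$. Then $\overline{v_ky}\in\Cl(x_k)$. Using $(\dagger)$ again, continue the sequence so that $\overline{v_ny}\in\Cl(x_n)$ for all $n\ge k$.

By (G2) there is $z\in Q$ with $\overline{v_nz}=x_n$ for all $n$. Then $z\in\cl_{v_0}(s)\subseteq Y$, and $y\in\cl_{v_n}(z)$ for all $n\ge k$. As $Y$ is located at $\eta$, there is $n\ge k$ with $\cl_{v_n}(z)\subseteq Y$. So $y\in Y$.
\end{proof}

\begin{lem}\label{chains}\
\begin{enumerate}
\item If $B\subseteq Y\in\F$, there is $X\in\F$ with $B\subseteq X\subseteq Y$ and $|X|\le|B|+\mu$.
\item $\F$ is closed under unions of chains.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\langle v_n\rangle$ approach a location of $Y$. Close $B$ under the operation which adds, for a finite set $s$, all those sets $\cl_{v_n}(s)$ that are contained in $Y$. The result is located at the same point as $Y$.

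(2) Let $\mathcal X\subseteq\F$ be a nonempty chain with union $Z$, and choose a location $\xi_X$ for each $X\in\mathcal X$. Take an ultrafilter on $\mathcal X$ containing all final segments. Deleting a vertex $v$ divides the other points into \emph{directions}, one for each neighbour of $v$. Call a direction \emph{large} if it contains $\xi_X$ for almost all $X$. If two points are not in a common direction at $v$, then $v$ is on the path between them.

Suppose that some vertex $v$ has no large direction. Then for each $X\in\mathcal X$ there is $Y\supseteq X$ in $\mathcal X$ with $v\in[\xi_X,\xi_Y]$. By Lemma \ref{interp}, $\cl_v(X)\subseteq Z$. So $Z$ is located at $v$.

Otherwise each vertex has exactly one large direction. Start anywhere, and let $v_{n+1}$ be the neighbour of $v_n$ in that direction. This walk never turns back, since two large directions cannot be disjoint. So it is a ray converging to an end $\eta$. Let $s\subseteq Z$ be finite, say $s\subseteq X\in\mathcal X$. If $\xi_X=\eta$, then $\cl_{v_n}(s)\subseteq X$ for all large $n$. If $\xi_X\ne\eta$, then for all large $n$ the point $\xi_X$ is outside the large direction at $v_n$. For such $n$ there is $Y\supseteq X$ in $\mathcal X$ with $v_n\in[\xi_X,\xi_Y]$, so $\cl_{v_n}(s)\subseteq Y$. Hence $Z$ is located at $\eta$.
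\end{proof}

The \emph{line} of a vertex $v$ is the increasing continuous chain $\langle v^{-1}[\Omega_\alpha\times\mu]:\alpha<\lambda^+\rangle$, and a \emph{block} is a member of some line. A block on the line of $v$ is located at $v$. By \eqref{move} the blocks form a single $\Gamma$-orbit, and of the lines of two adjacent vertices, one is a final segment of the other.

\begin{lem}\label{large}
The members of $\F$ of cardinality at least $\lambda$ are exactly $Q$ and the blocks.
\end{lem}
\begin{proof}
Clearly $Q$ and the blocks are in $\F$. For the converse we prove two claims.

\underline{Claim 1}: If $|Y|\ge\lambda$ and $\langle v_n\rangle$ approaches a location of $Y$, then $v_n^{-1}[\lambda\times\mu]\subseteq Y$ for some $n$.

\underline{Proof of Claim 1}: If not, there is $\epsilon<\lambda$ such that $v_n^{-1}[\epsilon\times\mu]\not\subseteq Y$ for every $n$. The map $y\mapsto\langle r_{\overline{v_ny}}\rest\epsilon:n<\omega\rangle$ takes at most $\mu^{\aleph_0}=\mu$ values, so it is constant on some $Y'\subseteq Y$ of cardinality $\lambda$. Fix $y\in Y'$. Only $\mu$ points $y'$ satisfy $\overline{v_ny'}=\overline{v_ny}$ for some $n$, so we can choose $y'\in Y'$ which does not. Then $\Delta(\overline{v_ny},\overline{v_ny'})\ge\epsilon$ for every $n$. By (C2) and (C3), $v_n^{-1}[\epsilon\times\mu]\subseteq\cl_{v_n}(y,y')$ for every $n$. The latter set lies in $Y$ for large $n$, a contradiction.

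It follows that if $|B|=\lambda$, then $\cl_v(B)$ is on the line of $v$, for every vertex $v$.

\underline{Claim 2}: If $B\subseteq B'$ are blocks and $B$ is on the line of $v$, then so is $B'$.

\underline{Proof of Claim 2}: Let $B'$ be on the line of $v'$. We use induction on the distance from $v$ to $v'$. If it is positive, let $w$ be the neighbour of $v$ in $[v,v']$. The block $\cl_w(B)$ is on the line of $w$, and it is contained in $B'$ by Lemma \ref{interp}. By induction $B'$ is on the line of $w$. Either this line is part of the line of $v$, or the line of $v$ is a final segment of it which contains $B$. In both cases $B'$ is on the line of $v$.

Now let $|Y|\geq\lambda$ and let $\langle v_n\rangle$ approach a location of $Y$. By Claim 1 there is $m$ such that $B=v_m^{-1}[\lambda\times\mu]\subseteq Y$. We show that each $y\in Y$ lies in a block between $B$ and $Y$.

Choose $n\ge m$ such that $B^*=\{x\in B:\cl_{v_n}(x,y)\subseteq Y\}$ has cardinality $\lambda$. By Lemma \ref{interp} the block $\cl_{v_n}(B)=v_n^{-1}[\Omega_\beta\times\mu]$ is contained in $Y$. If it contains $y$, we are done. Otherwise let $\alpha>\beta$ be least with $\overline{v_ny}\in\Omega_\alpha$. The set $\overline{v_n[B^*]}\subseteq\Omega_\alpha$ has cardinality $\lambda$, so its image under $e_\alpha$ is unbounded in $\lambda$. By (C3) and (C4),
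\[v_n^{-1}[\Omega_\alpha\times\mu]\subseteq\bigcup_{x\in B^*}\cl_{v_n}(x,y)\subseteq Y,\]
and this block is as required.

By Claim 2, $Y$ is a union of members of the line of $v_m$. So $Y$ is a block or $Y=Q$.
\end{proof}

It remains to turn the members of $\F$ into structures whose isomorphisms all come from $\Gamma$. For $\nu<\mu$ let $\Gamma_\nu$ be the free group on the set $\{t_i\rest(\nu+1):i<\lambda^+\}$, which has at most $\mu$ elements. We regard these groups as pairwise disjoint. Define homomorphisms on generators as follows:
\begin{itemize}
\item $\pi_\nu:\Gamma\to\Gamma_\nu$ sends $g_i$ to $t_i\rest(\nu+1)$;
\item $\pi_{\nu\nu'}:\Gamma_{\nu'}\to\Gamma_\nu$, for $\nu<\nu'$, restricts each generator;
\item $\sigma_\nu:\Gamma_\nu\to\Sigma$ sends each generator to its last term.
\end{itemize}
Let $P=\bigcup_{\nu<\mu}\Gamma_\nu$.

\begin{mydef}
For $X\subseteq Q$, the structure $\A(X)$ has as its universe the disjoint union of $P$ and
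\[\{c:\mu\to\mu\mid c=^*c_z\text{ for some }z\in X\}.\]
Its relations are:
\begin{enumerate}
\item a unary predicate for each $\Gamma_\nu$;
\item the graph of each $\pi_{\nu\nu'}$;
\item for each $w\in\Gamma_\nu$, the graph of right multiplication by $w$ on $\Gamma_\nu$;
\item for each $\zeta<\mu$, the relation $R_\zeta$ which holds of $w\in\Gamma_\nu$ and $c:\mu\to\mu$ when $\sigma_\nu(w)(\zeta)=c(\nu)$.
\end{enumerate}
\end{mydef}

The vocabulary has cardinality $\mu$, and $\A(X)$ has cardinality $|X|+\mu$. By (G3), $\A(X)\subseteq\A(Y)$ if and only if $X\subseteq Y$. Let $g\in\Gamma$ act on $\Gamma_\nu$ by left multiplication by $\pi_\nu(g)$, and on functions by
\[(gc)(\nu)=\sigma_\nu(\pi_\nu(g))(c(\nu)).\]
By (G3), $gc_z=^*c_{gz}$. All the relations are preserved, so $\Gamma$ acts on $\A(Q)$ by automorphisms, and $g[\A(X)]=\A(g[X])$.

The first part of the next proof is the argument of \cite[\S 3]{lush}.

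\begin{lem}\label{rigid}
Every embedding $h:\A(X)\to\A(Q)$ is the restriction of a member of $\Gamma$, and is determined by $h\rest P$.
\end{lem}
\begin{proof}
Let $1_\nu$ be the identity of $\Gamma_\nu$, and let $w_\nu=h(1_\nu)\in\Gamma_\nu$. By (3), $h$ acts on $\Gamma_\nu$ as left multiplication by $w_\nu$. By (2), $\pi_{\nu\nu'}(w_{\nu'})=w_\nu$. So the reduced length of $w_\nu$ is nondecreasing in $\nu$, and it is eventually constant because $\mu$ has uncountable cofinality. From then on, the reduced word of $w_\nu$ is obtained from that of $w_{\nu'}$ by restricting each letter, with no cancellation. The generators in any fixed position thus cohere to a function $\mu\to\Sigma$, which by (G4) is some $t_i$. This gives $g\in\Gamma$ with $\pi_\nu(g)=w_\nu$ for all $\nu$.

The embedding $g^{-1}h$ fixes $P$ pointwise. Since $R_\zeta(1_\nu,c)$ holds exactly when $c(\nu)=\zeta$, every element outside $P$ is determined by its relations to $P$. Hence $g^{-1}h$ is the identity, and the last assertion follows in the same way.
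\end{proof}

\begin{thm}\label{negative}
Assume $V=L$. Let $\mu$ be regular and uncountable, and let $\lambda=\mu^+$. There is a cofinality preserving forcing extension in which GCH fails only at $\mu$ and there is an AEC $\K$ such that:
\begin{enumerate}
\item $\LS(\K)=\mu$, and $\K$ has amalgamation and joint embedding and is $(<\aleph_0)$-tame;
\item $\K$ is categorical in $\lambda$ and $\lambda^+$;
\item $\K$ has no model of cardinality $\lambda^{++}$.
\end{enumerate}
\end{thm}
\begin{proof}
In the extension given by Lemma \ref{generic}, let $\K$ be the class of structures isomorphic to $\A(X)$ for some $X\in\F$, ordered by the substructure relation. By Lemma \ref{rigid} and the invariance of $\F$, the image of any embedding of a member of $\K$ into $\A(Q)$ is $\A(X)$ for some $X\in\F$. Moreover:
\begin{itemize}
\item[$(\ddagger)$] if $M\subseteq N$ are in $\K$, every embedding $h:M\to\A(Q)$ extends uniquely to $N$.
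\end{itemize}
To see this, take any embedding $h':N\to\A(Q)$. By Lemma \ref{rigid} there is $g\in\Gamma$ with $gh'\rest M=h$. Uniqueness holds because $h$ is already onto $P$.

Given a chain in $\K$, embed its first member into $\A(Q)$. By $(\ddagger)$ the extensions of this embedding to the other members cohere. Their images are $\A(X_j)$ for a chain of sets $X_j\in\F$. So the union of the given chain is isomorphic to $\A(\bigcup_jX_j)$, which is in $\K$ by Lemma \ref{chains}(2). Lemma \ref{chains}(1) gives the L\"owenheim-Skolem-Tarski axiom with $\LS(\K)=\mu$. The other axioms are automatic for the substructure relation.

Every model embeds into $\A(Q)$. This gives joint embedding and (3), and together with $(\ddagger)$ it gives amalgamation. It also shows that every Galois type over a model $M\subseteq\A(Q)$ is realized in $\A(Q)$. Distinct elements of $\A(Q)$ have different quantifier-free types over a single element of $P\subseteq M$. So $\K$ is $(<\aleph_0)$-tame.

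By Lemma \ref{large}, every model of cardinality $\lambda$ is isomorphic to $\A(B)$ for a block $B$, and these structures are isomorphic to each other because the blocks form one orbit. By the same lemma, $\A(Q)$ is the only model of cardinality $\lambda^+$ up to isomorphism. This proves (2).
\end{proof}

Combining Theorems \ref{positive} and \ref{negative} gives the result announced in the abstract.

\begin{cor}
If ZFC is consistent, then the following statement is independent of ZFC together with $2^{\aleph_2}<2^{\aleph_3}$: every AEC $\K$ with $\LS(\K)\le\aleph_1$ and $\Ii(\K,\aleph_2)=1\le\Ii(\K,\aleph_3)<2^{\aleph_3}$ has a model of cardinality $\aleph_4$. The same is true with categoricity in $\aleph_3$ in place of the bound on $\Ii(\K,\aleph_3)$.
\end{cor}

\begin{remark}
The class of Theorem \ref{negative} has $\lambda^+$ Galois types over its model of cardinality $\lambda$, so it is not stable in $\lambda$. By \cite{mvy}, no local counterexample with amalgamation in $\lambda$ can be stable in $\lambda$. There is no conflict with Shelah's theorem \cite{sh576} either, since $2^\mu=2^{\mu^+}$ in the extension.
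\end{remark}

The proof of Theorem \ref{positive} needs generic subsets of $\lambda$, and the proof of Theorem \ref{negative} needs $2^\mu>\lambda$. Neither method answers the following.

\begin{question}
Does GCH alone, or $V=L$, imply the conclusion of Theorem \ref{positive}? Can that conclusion be extended to singular $\lambda>\LS(\K)$ of uncountable cofinality?
\end{question}

\end{document}
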